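\documentclass[a4paper]{article}

\usepackage{microtype,fullpage,amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{noitemsep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bit}{\operatorname{bit}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pat}{P\u{a}tra\c{s}cu}

\begin{document}

\title{On the Space Complexity of Distance Oracles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hub labels can have almost quadratic total size even in sparse graphs.
It is a long-standing question whether some other data structure answers exact distance queries
quickly in much less space.
We give conditional lower bounds that apply to arbitrary data structures with unlimited
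preprocessing time, in unweighted graphs of maximum degree three.

Our main theorem is that a distance or reachability oracle with space $n^{2-\eps}$ and query time
$n^{\eps^2/200}$ yields nondeterministic circuits of size $2^{(1-\Omega(1))N}$ that count the
satisfying assignments of Boolean formulas with $N$ variables.
Thus \Pat's conjecture on reachability oracles follows from the non-uniform nondeterministic strong
exponential time hypothesis for formulas.
Under the same hypothesis, oracles that also count shortest paths in space $S$ and time $T$
satisfy $ST\ge n^{2-o(1)}$.
The latter bound holds for plain distance oracles as well, unless precomputation can defeat salting
for every hash function computable in small space.
In that case no oracle of near-linear size is polynomially faster than breadth-first search.
\end{abstract}

\section{Introduction}

A \emph{distance oracle} for a graph $G$ with $n$ vertices is a data structure that receives two
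vertices $s,t$ and returns $\dist(s,t)$, the length of a shortest $s$--$t$ path.
A \emph{reachability oracle} for a directed graph only reports whether an $s$--$t$ path exists.
We denote the space of an oracle by $S$ and its query time by $T$.
In a graph with $O(n)$ edges there are two obvious solutions.
A table of all answers has $S=\Ot(n^2)$ and $T=O(1)$, and a graph search has $S,T=\Ot(n)$.

On road networks one can do far better, for example with hub labeling~\cite{CHKZ}.
Babenko et al.~\cite{BGKSW} study the complexity of finding small hub labels and prove that
hierarchical labels are small when the highway dimension is small.
Some assumption on the graph is needed here: Kosowski, Uzna\'nski and Viennot~\cite{KUV} construct
graphs of degree three that require $n^{1-o(1)}$ hubs per vertex.
This leaves the question of whether the assumption is needed only for hub labeling or for every
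data structure.

\Pat~\cite{Pat} conjectured that reachability oracles for sparse graphs with constant query time
need almost quadratic space.
The known unconditional bounds have the form $S\ge n^{1+\Omega(1/T)}$~\cite{Pat,SVY}, so they say
nothing once $T$ is logarithmic.
Stronger bounds have been derived from other conjectures about data structures.
Cohen and Porat~\cite{CP} and \Pat\ and Roditty~\cite{PR} assume that set disjointness queries need
quadratic space.
This is the special case of reachability in which paths have two arcs.
The strong form of the assumption, due to Goldstein et al.~\cite{GKLP}, gives
$ST^2=\tilde\Omega(n^2)$, which is query time $\sqrt n$ for linear space.
To go beyond $\sqrt n$ they conjecture a tradeoff for reachability itself.
They also report being unable to relate these conjectures to the hardness of satisfiability.
Gajulapalli et al.~\cite{GGKS} recently used non-uniform hypotheses on NP-hard problems to bound
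the space of other data structures, such as those for online orthogonal vectors.
We are not aware of such a result for distance or reachability oracles.

We prove the following results.
All of them allow unlimited preprocessing time and hold for unweighted graphs of maximum degree
three.
\begin{itemize}
\item
Reachability queries can evaluate any small branching program.
An oracle with truly subquadratic space would compress the truth table of every such program by a
polynomial factor, with one query per lookup (Theorem~\ref{thm:complete}).
This result is unconditional.
\item
Assume that nondeterministic circuits cannot count the satisfying assignments of formulas
exponentially faster than exhaustive search (Hypothesis~\ref{hyp:count}). Then
  \begin{itemize}
  \item
  distance and reachability oracles with query time $n^{o(1)}$ need space $n^{2-o(1)}$
  (Theorem~\ref{thm:dist});
  \item
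  the same space is needed in the cell-probe model with a constant number of probes, which is
  \Pat's conjecture (Theorem~\ref{thm:cell});
  \item
  oracles that also count shortest paths satisfy $ST\ge n^{2-o(1)}$ (Theorem~\ref{thm:count}).
  \end{itemize}
\item
Assume that salting protects some small-space hash function against precomputation, as it provably
does for a random function (Hypothesis~\ref{hyp:salt}).
Then distance and reachability oracles satisfy $ST\ge n^{2-o(1)}$ (Theorem~\ref{thm:salt}).
\end{itemize}
For near-linear space the last two bounds give query time $n^{1-o(1)}$, which is tight.
The tradeoff $ST=\Ot(n^2)$ is proposed in~\cite{KUV} as a goal for sparse graphs, and our bounds
indicate that it cannot be surpassed.

The obstacle to a reduction from satisfiability is that we cannot afford to construct the oracle.
A nondeterministic algorithm can guess it, but then it has to check the guess.
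We build a graph whose query answers form the table of a low-degree polynomial, essentially the one
that Merlin sends in Williams' Merlin--Arthur protocol for counting~\cite{Wil}.
A wrong polynomial is wrong at most points.
Moreover, an oracle of $S$ bits can describe only $2^S$ polynomials, so one fixed set of about $S$
points exposes all wrong guesses.
If the oracle is smaller than the table, testing these points is cheaper than computing the table.

The geometry of our graph is known.
It uses Behrend's convexity argument~\cite{Beh} and changes one coordinate per layer, as in the
constructions of Hesse~\cite{Hes} and Kosowski et al.~\cite{KUV}; see also~\cite{KKR}.
There it serves to produce many unique paths.
We use it to let a path read almost $2\log n$ input bits many times, although a vertex can record
only $\log n$ bits.

\section{Preliminaries}

We write $[q]=\{0,\dots,q-1\}$ and identify $[p]$ with the field $\F_p$ when $p$ is prime.
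Logarithms are binary, and $\Ot$ hides polylogarithmic factors.

\subsection{Oracles}

An oracle for a class of graphs consists of an arbitrary map from graphs to bit strings and a query
algorithm.
The algorithm runs on a RAM with $O(\log n)$-bit words.
It receives $n,s,t$ and has read-only access to the string.
If it needs the graph, the graph is part of the string.
For constants $0\le\beta\le1\le\alpha\le2$, an \emph{$(\alpha,\beta)$-oracle} has space
$\Ot(n^\alpha)$ and query time $\Ot(n^\beta)$.

We take queries to be deterministic.
For $(\alpha,\beta)$-oracles this loses nothing.
If a query errs with probability at most $1/3$, then by a union bound there are $O(\log n)$ random
strings whose majority answer is correct for all $n^2$ queries, and we store them.

A \emph{counting oracle} for an undirected graph returns $\dist(s,t)$ together with the minimum of
$n$ and the number of shortest $s$--$t$ paths.
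Hub labels are used for such queries too~\cite{ZY}.

A directed graph is \emph{layered} if its vertices are partitioned into numbered layers and every
arc leads from a layer to the next one.
It is \emph{subcubic} if each vertex is incident to at most three arcs.
A \emph{path oracle} for such a graph returns the minimum of $n$ and the number of $s$--$t$ paths.

\begin{lemma}\label{lm:undir}
A distance (resp.\ counting) $(\alpha,\beta)$-oracle for unweighted undirected graphs of maximum
degree three gives a reachability (resp.\ path) $(\alpha,\beta)$-oracle for subcubic layered graphs.
\end{lemma}
\begin{proof}
Store the layer of each vertex and an oracle for the underlying undirected graph.
Let $s$ be in layer $i$ and $t$ in layer $j\ge i$.
Every undirected $s$--$t$ path has at least $j-i$ edges, and those with exactly $j-i$ edges are the
directed paths.
\end{proof}

\subsection{Counting Satisfying Assignments}

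A \emph{formula} is a binary tree of AND and OR gates with literals at the leaves.
Its size is the number of leaves.
A nondeterministic algorithm \emph{computes} a function if on every input some branch accepts, and
all accepting branches output the correct value.
We allow it random access to an advice string that depends only on the number of variables.

\begin{hypothesis}\label{hyp:count}
There is no $\gamma>0$ for which a nondeterministic algorithm with time and advice
$O(2^{(1-\gamma)N})$ computes the number of satisfying assignments of formulas with $N$ variables
and size at most $2^{\gamma N}$.
\end{hypothesis}

Nondeterministic RAMs with advice and nondeterministic circuits simulate each other with
polylogarithmic overhead~\cite{GS}, so this is a statement about circuit size.
It combines the non-uniform nondeterministic strong exponential time hypothesis of Carmosino et
al.~\cite{CGIMPS} with the passage from $k$-CNF to richer classes proposed by Abboud et
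al.~\cite{AHVW}.
The choice of class matters.
The hypotheses for clauses of bounded width were refuted in 2026, but those algorithms are not known
to beat exhaustive search exponentially even for CNF of unrestricted width (see~\cite{KPSXZ}).
Hypothesis~\ref{hyp:count} follows from the corresponding hypothesis for unsatisfiability of such
CNF, since it allows general formulas, large size, and counting.

\subsection{Programs}

\begin{definition}
A \emph{program} with $R$ passes and width $W$ reads $k$ pairs
$(x_1,a_1),\dots,(x_k,a_k)\in[q]^2$.
It has a set $\Sigma$ of $W$ states, a start state $\sigma_0$, an accepting state $\sigma_1$, and
functions $\delta_{ij}:\Sigma\times[q]^2\to\Sigma$ for $i\in[R]$ and $1\le j\le k$.
For each $(i,j)$ in lexicographic order it replaces its state $\sigma$ by
$\delta_{ij}(\sigma,x_j,a_j)$.
It accepts if it ends in $\sigma_1$.
\end{definition}

Let $q=2^b$.
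A Boolean branching program with $B$ nodes on $2kb$ input bits is a program with $R=W=B$.
The state is the current node, and it advances when the current pair contains the bit tested by
that node.

For arithmetic formulas we use the theorem of Ben-Or and Cleve~\cite{BC}, combined with Brent's
depth reduction~\cite{Bre}.

\begin{theorem}[\cite{BC,Bre}]\label{thm:bc}
An arithmetic formula of size $M$ over a field can be evaluated by a sequence of $M^{O(1)}$
instructions on three registers with fixed initial contents.
Each instruction multiplies a register by a constant or a variable, and adds the product to, or
subtracts it from, another register.
\end{theorem}

\section{Paths and Programs}\label{sec:sim}

\subsection{The Construction}

Fix constants $k\ge1$ and $0\le f\le k$, and let $d=2k-f$.
We split the input of a program $\Pi$ into two parts,
$$
z=(x_1,\dots,x_f)\in[q]^f
\qquad\text{and}\qquad
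y=(x_{f+1},\dots,x_k,a_1,\dots,a_k)\in[q]^d .
$$
The endpoints of a query will specify $y$, and the path will choose $z$.

We first build a layered graph $H$ of unbounded degree.
Every layer is a copy of the set of triples $(c,e,\sigma)$, where $c\in[2Rq]^k$, $e$ is an integer
with $|e|\le4Rkq^2$, and $\sigma\in\Sigma$.
Consecutive layers are joined by the following steps, in the order listed.
Components that are not mentioned stay the same, and an arc is omitted if its head would be out of
range.
\begin{enumerate}
\item
\emph{Entry steps} $j=1,\dots,f$.
For each $x\in[q]$ there is an arc that adds $2c_jx$ to $e$ and then sets $c_j=x$.
\item
\emph{Main steps} $(i,j)$ for $i\in[R]$ and $1\le j\le k$, in lexicographic order.
For each $u\in[q]$ with $c_j-iu\in[q]$ there is an arc that replaces $\sigma$ by
$\delta_{ij}(\sigma,c_j-iu,u)$, adds $u^2$ to $e$, and adds $u$ to $c_j$.
\item
\emph{Exit steps} $j=1,\dots,f$.
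For each $a\in[q]$ there is an arc that subtracts $2ac_j$ from $e$ and then sets $c_j=a$.
\end{enumerate}
For each $y$ we define a vertex $s(y)$ in the first layer and a vertex $t(y)$ in the last one:
\begin{align*}
s(y)&=\bigl((a_1,\dots,a_f,\;x_{f+1},\dots,x_k),\;0,\;\sigma_0\bigr),\\
t(y)&=\Bigl((a_1,\dots,a_f,\;x_{f+1}+Ra_{f+1},\dots,x_k+Ra_k),\;
        R\sum_{j>f}a_j^2-R\sum_{j\le f}a_j^2,\;\sigma_1\Bigr).
\end{align*}

\begin{lemma}\label{lm:paths}
The number of $s(y)$--$t(y)$ paths in $H$ equals the number of $z\in[q]^f$ such that $\Pi$ accepts
$(y,z)$.
\end{lemma}
\begin{proof}
Consider an $s(y)$--$t(y)$ path.
Let $z=(x_1,\dots,x_f)$ be its choices in the entry steps and $u_{ij}$ its choice in step $(i,j)$.
Put $U_j=\sum_iu_{ij}$.
For $j>f$ the endpoints force $U_j=Ra_j$.
For $j\le f$ the exit step must choose $a_j$.
So entry step $j$ adds $2a_jx_j$ to $e$, and exit step $j$ subtracts $2a_j(x_j+U_j)$.
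The final value of $e$ is therefore
$$
e=\sum_{i,j}u_{ij}^2-2\sum_{j\le f}a_jU_j .
$$
It follows that
$$
\sum_{i,j}(u_{ij}-a_j)^2
=e-2\sum_{j>f}a_jU_j+R\sum_ja_j^2
=e-R\sum_{j>f}a_j^2+R\sum_{j\le f}a_j^2=0,
$$
where the last equality is the definition of $t(y)$.
Hence $u_{ij}=a_j$ for all $i,j$, and the path is determined by $z$.
Before step $(i,j)$ we have $c_j=x_j+ia_j$, so this step applies $\delta_{ij}$ to the pair
$(x_j,a_j)$.
Thus the states along the path form the run of $\Pi$ on $(y,z)$, and the run accepts.

Conversely, suppose that $\Pi$ accepts $(y,z)$, and make the choices above.
At all times $0\le c_j\le(R+1)(q-1)<2Rq$.
At most $(R+2)kq^2$ is added to $e$ in total, and at most $4Rkq^2$ is subtracted.
So all the required arcs exist, and they form an $s(y)$--$t(y)$ path.
\end{proof}

\begin{theorem}\label{thm:sim}
For every program $\Pi$ there is a subcubic layered graph with
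$$
n=\Ot(R^{k+2}q^{k+3}W)
$$
vertices in which, for every $y$, the number of $s(y)$--$t(y)$ paths is the number of $z$ such that
$\Pi$ accepts $(y,z)$.
Here $n\ge q^k$.
The value $n$ and the maps $s,t$ depend only on $k,f,q,R,W$, and the maps can be evaluated in time
polynomial in $\log n$.
\end{theorem}
\begin{proof}
The graph $H$ has $O(R)$ layers of $O((Rq)^kRq^2W)$ vertices each, and its out-degrees are at most
$q$.
So some $A=O(R^{k+2}q^{k+3}W)$ bounds its numbers of vertices and arcs.
Replace each vertex $v$ by a binary in-tree with a leaf for each arc entering $v$, a binary out-tree
with a leaf for each arc leaving $v$, and an arc from the first root to the second.
Place all these leaves at depth $\lceil\log A\rceil$, allowing nodes with one child.
Each arc of $H$ now joins its two leaves.

The new graph is layered and subcubic, and it has $O(A\log A)$ vertices.
If we identify $v$ with the root of its in-tree, the numbers of paths are preserved.
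Number these roots first, in lexicographic order of their layers and triples.
Finally, add isolated vertices so that $n$ depends only on the parameters.
\end{proof}

If $k$ is large and $R,W$ are small, then $n$ is about $q^k$.
The program then has about $n^2$ inputs, and the parameter $f$ divides them between queries and
paths.

\subsection{Completeness}

With $f=0$ the construction shows that a small oracle would compress all functions that are
computable in small space.

\begin{theorem}\label{thm:complete}
Let $0<\eps\le1$, and suppose that subcubic layered graphs have a reachability oracle with space
$\Ot(n^{2-\eps})$.
Then every function $h:\{0,1\}^\ell\to\{0,1\}$ that has a branching program with at most
$2^{\eps^2\ell/600}$ nodes can be stored in $O(2^{(1-\eps/4)\ell})$ bits, so that $h(y)$ is the
answer to a single oracle query in a graph with $O(2^\ell)$ vertices.
The query is computed from $y$ alone in time polynomial in $\ell$.
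\end{theorem}
\begin{proof}
Let $k=\lceil32/\eps\rceil\le33/\eps$, $f=0$, $b=\lceil\ell/2k\rceil$ and $q=2^b$.
Since $\ell\le66b/\eps$, we can compute $h$ by a program with $R,W\le q^{\eps/8}$.
Theorem~\ref{thm:sim} gives $n=\Ot(q^{(k+3)(1+\eps/8)})$.
This is $O(q^{k(1+\eps/4)})$, because $\eps k/8\ge4>3(1+\eps/8)$.
Finally, $(2-\eps)(1+\eps/4)<2(1-\eps/4)$ and $q^{2k}=O(2^\ell)$.
\end{proof}

The theorem does not depend on the machine model.
For instance, suppose that some functions with branching programs of size $2^{o(\ell)}$ require
space $2^{(1-o(1))\ell}$ whenever a lookup makes $\ell^{O(1)}$ cell probes.
Then reachability with polylogarithmically many probes requires space $n^{2-o(1)}$.

\section{Oracles and Satisfiability}\label{sec:sat}

In this section we turn an oracle into a nondeterministic counting algorithm.

\begin{theorem}\label{thm:main}
Let $k\ge1$ and $0\le f\le k$ be integers, let $0\le\rho\le1$, and put $\nu=k+7+\rho(k+2)$.
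Suppose that subcubic layered graphs have a path $(\alpha,\beta)$-oracle with
\begin{equation}\label{eq:main}
\alpha\nu<2k-f\qquad\text{and}\qquad\beta\nu<f+\rho .
\end{equation}
Then Hypothesis~\ref{hyp:count} is false.
If $f=0$, a reachability oracle suffices.
\end{theorem}

\subsection{The Polynomial}

Let $d=2k-f$.
For a large integer $b$ put $K=2^b$ and $g=\lfloor\rho b\rfloor$.
It is enough to consider formulas with $N=2kb+g$ variables, since any formula reaches this form
after we add $O(1)$ unused variables.
We allow size up to $M=\lfloor K^\eta\rfloor$, where $0<\eta<1$ is a constant chosen at the end.
We write $X\lesssim Y$ if $X\le K^{C\eta}Y$ for all large $b$, with a constant $C$ that depends only
on $k$.
This notation absorbs fixed powers of $M$ and of $b$.

Fix a prime $p$ with $2MK\le p\le4MK$.
Given a formula $\varphi$, replace $\neg v$ by $1-v$, $v\wedge w$ by $vw$, and $v\vee w$ by
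$1-(1-v)(1-w)$.
The result is an arithmetic formula $\hat\varphi$ over $\F_p$ of size $O(M)$ and degree at most $M$
that agrees with $\varphi$ on Boolean inputs.
Let $\bit:\F_p\to\F_p^b$ be the tuple of polynomials of degree less than $K$ that maps each element
of $[K]$ to its binary expansion.
We apply $\bit$ to vectors coordinatewise.
Divide the variables of $\varphi$ into groups of $db$, $fb$ and $g$ variables, and define
$$
P_\varphi(y,z)=\sum_{r\in\{0,1\}^g}\hat\varphi(\bit(y),\bit(z),r),
\qquad
F_\varphi(y)=\sum_{z\in[K]^f}P_\varphi(y,z)
\qquad(y\in\F_p^d).
$$
Call a function $\F_p^d\to\F_p$ \emph{low-degree} if it is a polynomial of total degree less than
$MK$.
We use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:count}
$F_\varphi$ is low-degree.
For $y\in[K]^d$ its value is the number, modulo $p$, of satisfying assignments of $\varphi$ that
extend $\bit(y)$.
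\item\label{f:eval}
Given $\varphi$ and a table of $\bit$, one value of $F_\varphi$ can be computed from the definition
in time $\lesssim K^{f+\rho}$.
\item\label{f:dist}
Two distinct low-degree functions differ on at least half of $\F_p^d$.
This is the Schwartz--Zippel lemma, as $MK\le p/2$.
\item\label{f:test}
Given the table of a function $\F_p^d\to\F_p$, we can decide in time $\Ot(p^d)$ whether it is
low-degree.
Indeed, the function is represented by a unique polynomial of degree less than $p$ in each variable.
We find its coefficients by $d$ rounds of $p^{d-1}$ univariate interpolations, each of which takes
time $\Ot(p)$~\cite{GG}.
\end{enumerate}

\subsection{Compression}

The oracle gives a short description of $F_\varphi$ from which values can be read quickly.

\begin{lemma}\label{lm:compress}
There are a length $L\lesssim K^{\alpha\nu}$ and a deterministic decoder with the following
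properties.
For every $D\in\{0,1\}^L$ and $y\in\F_p^d$ the decoder outputs a value $F^D(y)\in\F_p$ in time
$\lesssim K^{\beta\nu}$.
For every formula $\varphi$ of size at most $M$ there is a $D$ with $F^D=F_\varphi$.
\end{lemma}
\begin{proof}
Take $q=p$.
For $0\le i<\lceil\log p\rceil$ we construct a program $\Pi_i$ that accepts $(y,z)$ if and only if
$z\in[K]^f$ and binary digit $i$ of $P_\varphi(y,z)\in[p]$ is one.
Its state consists of a flag, three registers and a running sum, so $W=2p^4$.
The first pass records in the flag whether $z\in[K]^f$.
Then, for each $r\in\{0,1\}^g$ in turn, the program evaluates $\hat\varphi(\bit(y),\bit(z),r)$ by
Theorem~\ref{thm:bc}, adds the result to the sum, and resets the registers.
For fixed $r$, every variable of $\hat\varphi$ is a constant or a function of one input pair.
So one pass per instruction is enough, and $R=2^gM^{O(1)}\lesssim K^\rho$.
The last transition tests the flag and digit $i$ of the sum.
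We add idle passes to make $R$ the same for all $\varphi$.

By Theorem~\ref{thm:sim}, the graph $G_i$ of $\Pi_i$ has
$$
n\lesssim K^{\rho(k+2)}\cdot K^{k+3}\cdot K^4=K^\nu
$$
vertices.
Let $w_i(y)$ be the number of $s(y)$--$t(y)$ paths in $G_i$.
Then
$$
F_\varphi(y)=\sum_i2^iw_i(y)\bmod p .
$$
We have $w_i(y)\le K^f\le n$, so a path oracle returns $w_i(y)$.
If $f=0$, then $w_i(y)\le1$, and a reachability oracle returns it too.

Let $D$ be the concatenation of the oracles for the graphs $G_i$, padded to a common length.
The decoder asks the query $s(y),t(y)$ in each part of $D$ and outputs the sum above.
For an arbitrary string $D$, a query that exceeds the time bound or otherwise fails is given the
answer zero.
\end{proof}

\subsection{Verification}

The next lemma uses the union bound behind Adleman's theorem~\cite{Adl} and Occam's
razor~\cite{BEHW}.

\begin{lemma}\label{lm:test}
There is a set $Z\subseteq\F_p^d$ with $|Z|\lesssim K^{\alpha\nu}$ such that the following holds for
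all formulas $\varphi$ of size at most $M$ and all $D\in\{0,1\}^L$.
If $F^D$ is low-degree and agrees with $F_\varphi$ on $Z$, then $F^D=F_\varphi$.
\end{lemma}
\begin{proof}
There are at most $2^{L'}$ formulas, where $L'=O(M\log N)$.
Choose $L+L'+1$ points of $\F_p^d$ independently and uniformly.
Fix $\varphi$ and $D$ such that $F^D$ is low-degree and differs from $F_\varphi$.
By~\ref{f:dist}, the two functions agree on all chosen points with probability at most
$2^{-L-L'-1}$.
There are at most $2^{L+L'}$ such pairs, so some choice of points separates all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The advice contains the numerical parameters, the table of $\bit$, and the set $Z$.
None of these depends on the input.
Given $\varphi$, the algorithm does the following.
\begin{enumerate}
\item Guess $D\in\{0,1\}^L$.
\item Compute $F^D(y)$ for all $y\in\F_p^d$, and reject unless $F^D$ is low-degree.
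\item Compute $F_\varphi(y)$ for all $y\in Z$, and reject unless $F^D$ agrees with these values.
\end{enumerate}
By Lemma~\ref{lm:compress} some branch passes both tests.
By Lemma~\ref{lm:test} every branch that passes them holds the table of $F_\varphi$.

For large $b$ the interval $[2MK,4MK]$ contains $k+1$ primes.
We run the procedure for each of them, with its own advice.
For $y\in[K]^d$, the number of satisfying assignments that extend $\bit(y)$ is at most
$K^f2^g\le K^{k+1}$, which is less than the product of the primes.
We recover this number by~\ref{f:count} and the Chinese remainder theorem, and output the sum over
all $y\in[K]^d$.

By~\ref{f:test}, the second step and the final summation take time $\lesssim K^{d+\beta\nu}$.
By~\ref{f:eval}, the third step takes time $\lesssim K^{\alpha\nu+f+\rho}$.
This also bounds the lengths of the guess and the advice.
Let
$$
\theta=\min\{d-\alpha\nu,\;f+\rho-\beta\nu\},
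$$
which is positive by~\eqref{eq:main}.
Since $d+f=2k$, time and advice are $\lesssim K^{2k+\rho-\theta}$.
We have $K^{2k+\rho}\le2^{N+1}$, so for a sufficiently small $\eta$ both are $O(2^NK^{-\theta/2})$.
As $N\le(2k+1)b$, the algorithm violates Hypothesis~\ref{hyp:count} with
$\gamma=\min\{\eta,\theta\}/(4k+4)$.
\end{proof}

\section{Lower Bounds}

In this section distance and counting oracles are for unweighted undirected graphs of maximum degree
three, and reachability oracles are for subcubic layered graphs.
By Lemma~\ref{lm:undir} it suffices to consider layered graphs in the proofs.

\subsection{Distance and Reachability}

\begin{theorem}\label{thm:dist}
Assume Hypothesis~\ref{hyp:count}, and let $0<\eps\le1$.
There is no distance oracle and no reachability oracle with space $\Ot(n^{2-\eps})$ and query time
$\Ot(n^{\eps^2/200})$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:main} with $f=0$, $\rho=\eps/4$ and $k=\lceil32/\eps\rceil\le33/\eps$.
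Since $\eps k/4\ge8$,
$$
\nu\le k+\eps k/4+8\le k(1+\eps/2)<50/\eps .
$$
Therefore $(2-\eps)\nu\le k(2-\eps^2/2)<2k$ and $\nu\eps^2/200<\eps/4=\rho$.
These are the inequalities~\eqref{eq:main}.
\end{proof}

An array of labels is an oracle, so the theorem applies to distance labels of any form.

\begin{corollary}
Under Hypothesis~\ref{hyp:count}, no distance labeling for graphs of maximum degree three has
average label length $O(n^{1-\eps})$ and decoding time $O(n^{\eps^2/200})$, even if the decoder has
random access to the labels.
\end{corollary}

In the \emph{cell-probe model} the oracle is divided into cells of $O(\log n)$ bits.
A query is charged only for the cells it reads, and its computation may be arbitrary.

\begin{theorem}\label{thm:cell}
Assume Hypothesis~\ref{hyp:count}, and let $0<\eps\le1$.
There is no deterministic cell-probe oracle for distance or reachability with $O(n^{2-\eps})$ cells
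and $O(1)$ probes.
\end{theorem}
\begin{proof}
The next action of a query is a function of $s$, $t$ and the $O(\log n)$ bits read so far.
So the query algorithm is described by a table of size $n^{O(1)}$ that does not depend on the graph.
With this table a RAM answers a query in constant time.
Use the parameters of Theorem~\ref{thm:dist}, and add the tables for the $k+1$ graph sizes that
occur to the advice in Theorem~\ref{thm:main}.
We get constants $\gamma>0$ and $C\ge1$ and a counting algorithm for formulas with $N'$ variables
and size at most $2^{\gamma N'}$, with time $O(2^{(1-\gamma)N'})$ and advice $O(2^{CN'})$.

Given a formula with $N$ variables, put $N'=\lfloor N/2C\rfloor$.
Run this algorithm for every assignment to the first $N-N'$ variables, always with the same advice,
and add the results.
The time is $\Ot(2^{N-\gamma N'})$ and the advice is $O(2^{N/2})$.
This contradicts Hypothesis~\ref{hyp:count}.
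\end{proof}

\subsection{Counting Shortest Paths}

In Theorem~\ref{thm:dist} the terms of $F_\varphi(y)$ are added one after another along a single
path.
A counting oracle can add them over parallel paths, which gives a much stronger tradeoff.

\begin{lemma}\label{lm:param}
Let $\alpha\ge1$, $\beta\ge0$ and $\alpha+\beta<2$.
There are integers $1\le f\le k$ with $\alpha(k+7)<2k-f$ and $\beta(k+7)<f$.
\end{lemma}
\begin{proof}
Choose $k$ with $(\alpha+\beta)(k+7)+1<2k$, and let $f=\lfloor\beta(k+7)\rfloor+1$.
Both inequalities follow.
The first one and $\alpha\ge1$ give $f\le k$.
\end{proof}

\begin{theorem}\label{thm:count}
Under Hypothesis~\ref{hyp:count}, every counting $(\alpha,\beta)$-oracle has $\alpha+\beta\ge2$.
\end{theorem}
\begin{proof}
If $\alpha+\beta<2$, apply Theorem~\ref{thm:main} with $\rho=0$ and with $k,f$ from
Lemma~\ref{lm:param}.
\end{proof}

\subsection{Distance Oracles vs.\ Graph Search}

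We now obtain the same tradeoff for distances, from a different assumption.
Let $h(y,z)$ be a predicate on $\{0,1\}^{db}\times\{0,1\}^{fb}$.
Think of $y$ as a salt and of $z$ as a password, with $h(y,z)=1$ if the pair hashes to zero.
Put $Q=2^{db}$ and $U=2^{fb}$.
An \emph{inverter} is a RAM algorithm with access to a precomputed table that may depend arbitrarily
on $h$.
Given a $y$ for which exactly one $z$ satisfies $h(y,z)=1$, it must output that $z$.
It can store all $Q$ answers, or it can try all $U$ passwords.
Salting is meant to ensure that it has to do one or the other.

\begin{hypothesis}\label{hyp:salt}
There are no integers $d\ge f\ge1$ and constant $\gamma>0$ for which an inverter with table size
$O(Q^{1-\gamma})$ and time $O(U^{1-\gamma})$ handles, for all large $b$, every predicate that has a
branching program with at most $2^{\gamma b}$ nodes.
\end{hypothesis}

These predicates include all formulas of polynomial size and all functions computable in workspace
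$o(b)$.
For a random function the analogous statement is a theorem; see Dodis, Guo and Katz~\cite{DGK} for
more general results.
We include a short proof of the version that matches our definition.
It is evidence for the hypothesis and is not used below.

\begin{lemma}
Let the values $h(y,z)$ be independent, each equal to one with probability $1/U$.
Fix an inverter that has a table of $Q/2$ bits and evaluates $h$ at no more than $U/66-1$ points per
query.
The probability that some table makes it correct for $h$ is $2^{-\Omega(Q)}$.
\end{lemma}
\begin{proof}
Each $y$ has exactly one solution with probability $(1-1/U)^{U-1}\ge1/e$.
By the Chernoff bound, at least $J=\lceil Q/3\rceil$ values of $y$ do, except with probability
$2^{-\Omega(Q)}$.
Fix a table, run the inverter on all $y$, and evaluate $h$ at its outputs.
This reveals at most $QU/66$ values of $h$.
The probability that at least $J$ of them are ones is at most
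$\binom{\lfloor QU/66\rfloor}{J}U^{-J}\le(3e/66)^J\le2^{-Q}$.
Take a union bound over the $2^{Q/2}$ tables.
\end{proof}

\begin{theorem}\label{thm:salt}
Under Hypothesis~\ref{hyp:salt}, every distance or reachability $(\alpha,\beta)$-oracle has
$\alpha+\beta\ge2$.
\end{theorem}
\begin{proof}
Suppose that $\alpha+\beta<2$.
Take $k,f$ from Lemma~\ref{lm:param}, and let $d=2k-f\ge f$ and $q=2^b$.
Choose $0<\gamma\le1/(k+3)$ so small that
$$
\alpha(k+7)<(1-\gamma)d\qquad\text{and}\qquad\beta(k+7)<(1-\gamma)f .
$$
Let $h$ have a branching program with at most $q^\gamma$ nodes.
For $1\le i\le fb$, let $h_i(y,z)$ be the conjunction of $h(y,z)$ and bit $i$ of $z$.
This predicate has a program with $R,W=O(q^\gamma)$.
Its graph from Theorem~\ref{thm:sim} has $\Ot(q^{(k+3)(1+\gamma)})=O(q^{k+7})$ vertices.

The table of the inverter consists of reachability oracles for these $fb$ graphs.
If $y$ has a unique solution $z$, then $t(y)$ is reachable from $s(y)$ in graph $i$ if and only if
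bit $i$ of $z$ is one.
So $fb$ queries determine $z$.
The table has size $\Ot(q^{\alpha(k+7)})=O(Q^{1-\gamma})$, and the time is
$\Ot(q^{\beta(k+7)})=O(U^{1-\gamma})$.
This contradicts Hypothesis~\ref{hyp:salt}.
\end{proof}

\begin{corollary}
Under Hypothesis~\ref{hyp:salt}, no distance oracle with space $n^{1+o(1)}$ has query time
$O(n^{1-\eps})$ for any $\eps>0$.
Under Hypothesis~\ref{hyp:count}, the same is true for counting oracles.
\end{corollary}

Breadth-first search answers both kinds of queries in linear time, so the exponent in the corollary
is optimal.

\section{Concluding Remarks}

Our reductions are unconditional, but the lower bounds rest on unproved hypotheses.
Subject to them, sparsity alone does not make small and fast oracles possible, and a structural
assumption such as low highway dimension is needed whatever the data structure.

For plain distances, Hypothesis~\ref{hyp:count} gives only a small power of $n$ as a bound on the
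query time.
We do not know whether it implies the tradeoff $ST\ge n^{2-o(1)}$ that we derived from
Hypothesis~\ref{hyp:salt}.
This tradeoff is attained at both of its ends.
Whether it can be attained in between, for example with $S=\Ot(n^{3/2})$ and $T=\Ot(\sqrt n)$ as
asked in~\cite{KUV}, remains open.

{\small
\begin{thebibliography}{99}

\bibitem{AHVW}
A.~Abboud, T.~D. Hansen, V.~Vassilevska Williams, and R.~Williams.
Simulating branching programs with edit distance and friends.
In \emph{STOC}, 2016.

\bibitem{Adl}
L.~Adleman.
Two theorems on random polynomial time.
In \emph{FOCS}, 1978.

\bibitem{BGKSW}
M.~Babenko, A.~V. Goldberg, H.~Kaplan, R.~Savchenko, and M.~Weller.
On the complexity of hub labeling.
arXiv:1501.02492, 2015.

\bibitem{Beh}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Natl. Acad. Sci. USA}, 32, 1946.

\bibitem{BC}
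M.~Ben-Or and R.~Cleve.
Computing algebraic formulas using a constant number of registers.
\emph{SIAM J. Comput.}, 21(1), 1992.

\bibitem{BEHW}
A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth.
Occam's razor.
\emph{Inform. Process. Lett.}, 24(6), 1987.

\bibitem{Bre}
R.~P. Brent.
The parallel evaluation of general arithmetic expressions.
\emph{J. ACM}, 21(2), 1974.

\bibitem{CGIMPS}
M.~L. Carmosino, J.~Gao, R.~Impagliazzo, I.~Mihajlin, R.~Paturi, and S.~Schneider.
Nondeterministic extensions of the strong exponential time hypothesis and consequences for
non-reducibility.
In \emph{ITCS}, 2016.

\bibitem{CHKZ}
E.~Cohen, E.~Halperin, H.~Kaplan, and U.~Zwick.
Reachability and distance queries via 2-hop labels.
\emph{SIAM J. Comput.}, 32(5), 2003.

\bibitem{CP}
H.~Cohen and E.~Porat.
On the hardness of distance oracle for sparse graph.
arXiv:1006.1117, 2010.

\bibitem{DGK}
Y.~Dodis, S.~Guo, and J.~Katz.
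Fixing cracks in the concrete: Random oracles with auxiliary input, revisited.
In \emph{EUROCRYPT}, 2017.

\bibitem{GGKS}
K.~Gajulapalli, A.~Golovnev, S.~King, and S.~Saraogi.
Online orthogonal vectors revisited.
arXiv:2605.04798, 2026.

\bibitem{GG}
J.~von zur Gathen and J.~Gerhard.
\emph{Modern Computer Algebra}.
Cambridge University Press, third edition, 2013.

\bibitem{GKLP}
I.~Goldstein, T.~Kopelowitz, M.~Lewenstein, and E.~Porat.
Conditional lower bounds for space/time tradeoffs.
In \emph{WADS}, 2017. arXiv:1706.05847.

\bibitem{GS}
Y.~Gurevich and S.~Shelah.
Nearly linear time.
In \emph{Logic at Botik}, 1989.

\bibitem{Hes}
W.~Hesse.
Directed graphs requiring large numbers of shortcuts.
In \emph{SODA}, 2003.

\bibitem{KKR}
T.~Kopelowitz, A.~Korin, and L.~Roditty.
Hardness results for approximate distance labeling in sparse graphs.
arXiv:2611.02821, 2026.

\bibitem{KUV}
A.~Kosowski, P.~Uzna\'nski, and L.~Viennot.
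Hardness of exact distance queries in sparse graphs through hub labeling.
In \emph{PODC}, 2019. arXiv:1902.07055.

\bibitem{KPSXZ}
M.~Kundu, F.~Panolan, S.~Saurabh, J.~Xue, and M.~Zehavi.
After ETH: Foundations of subexponential parameterized algorithms.
arXiv:2612.03668, 2026.

\bibitem{Pat}
M.~\Pat.
Unifying the landscape of cell-probe lower bounds.
\emph{SIAM J. Comput.}, 40(3), 2011.

\bibitem{PR}
M.~\Pat\ and L.~Roditty.
Distance oracles beyond the Thorup--Zwick bound.
\emph{SIAM J. Comput.}, 43(1), 2014.

\bibitem{SVY}
C.~Sommer, E.~Verbin, and W.~Yu.
Distance oracles for sparse graphs.
In \emph{FOCS}, 2009.

\bibitem{Wil}
R.~Williams.
Strong ETH breaks with Merlin and Arthur: Short non-interactive proofs of batch evaluation.
In \emph{CCC}, 2016.

\bibitem{ZY}
Y.~Zhang and J.~X. Yu.
Hub labeling for shortest path counting.
In \emph{SIGMOD}, 2020.

\end{thebibliography}
}

\end{document}
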